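\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Div}{div}

\title{Finite Morse index solutions of semilinear elliptic equations in generic domains}
\author{Claude}
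\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a generic smooth bounded domain of $\RR^n$, every nonnegative weak solution of finite Morse index to the Dirichlet problem for $-\Delta u=f(u)$ is bounded. Here $f$ is convex and superlinear, with no upper bound on its growth or on $n$. For supercritical $f$ we deduce that a generic domain carries only finitely many positive solutions of each index. This covers the Lane--Emden equation beyond the Joseph--Lundgren exponent and the Gelfand problem beyond dimension nine.

The proof requires no classification of singularities. Convexity attaches to each singular solution a linear constraint on all other solutions, and this constraint makes singular solutions a codimension-one phenomenon.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^n$, $n\geq 3$, be a smooth bounded domain. We study the problem
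\begin{equation}\label{eq:main}
-\Delta u=f(u)\ \text{ in }\Omega,\qquad u\geq 0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
When $f(t)$ grows faster than $t^{(n+2)/(n-2)}$, solutions of finite energy can be unbounded, and it is a basic problem to decide when a bound on the Morse index restores regularity and compactness. It does so in low dimensions. It does not in high dimensions: for $R^2=2(n-2)$, the function
\begin{equation}\label{eq:JL}
u(x)=\log (R^2/|x|^2)
\end{equation}
solves $-\Delta u=e^u$ in $B_R$, and it has index zero as soon as $n\geq 10$. What remains is to ask whether such solutions survive a perturbation of the domain.

We show that they do not, in any dimension. For the two model equations our results read as follows (Corollaries \ref{coro:LE} and \ref{coro:gelfand} give the precise versions).

\begin{theorem}[Generic Lane--Emden problem, informal]
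Let $p>\frac{n+2}{n-2}$. Every smooth bounded domain has arbitrarily small $C^\infty$ perturbations in which all nonnegative finite index solutions of $-\Delta u=u^p$ with zero boundary values are classical, and in which there are finitely many of each index.
\end{theorem}

\begin{theorem}[Generic Gelfand problem, informal]
In a generic domain, solutions of $-\Delta u=\lambda e^u$ with zero boundary values and bounded index can blow up only at a closed nowhere dense set of values $\lambda>0$.
\end{theorem}

\subsection{Previous work on stable solutions}
Solutions of index zero are called stable. Joseph--Lundgren \cite{JL} analyzed the radial problem and found two thresholds for the appearance of singular stable solutions: $n=10$ for the exponential, and
\[
p_{JL}=1+\frac{4}{n-4-2\sqrt{n-1}}\qquad(n\geq 11)
\]
for powers. Crandall--Rabinowitz \cite{CR} proved bounds below these thresholds in general domains. Cabr\'e--Figalli--Ros-Oton--Serra \cite{CFRS} showed that stable solutions are smooth for general convex nonlinearities when $n\leq 9$. In higher dimensions there are sharp integral estimates \cite{PZZ} and bounds on the size of the singular set \cite{DDF,Wang,FF}.

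Generic regularity is classical for stable solutions when $f(0)>0$. By \cite{BCMR,Martel,BV}, an unbounded stable solution of $-\Delta u=\lambda f(u)$ in $H^1_0(\Omega)$ exists only at the extremal value of $\lambda$, so a dilation of $\Omega$ removes it. This argument uses that stable solutions are minimal and ordered in $\lambda$. It says nothing about unstable solutions, and every positive solution of the Lane--Emden problem is unstable.

\subsection{Morse index}\label{subsec:index}
A \emph{weak solution} of \eqref{eq:main} is a function $0\leq u\in H^1_0(\Omega)$ with $f(u)\in L^1_{\rm loc}(\Omega)$ that solves the equation in distributions. We extend it by zero to $\RR^n$. Our $f$ will be nonnegative, so the equation can be tested against every function in $H^1_0(\Omega)$ \cite{BB}. Set
\[
L_u=-\Delta-f'(u),\qquad Q_u(\phi)=\int_\Omega|\nabla\phi|^2-f'(u)\phi^2 .
\]
The \emph{Morse index} $\ind u$ is the supremum of the dimensions of subspaces of $C_c^\infty(\Omega)$ on whose nonzero elements $Q_u<0$. We call $u$ \emph{stable in} an open set $U\subset\RR^n$ if $Q_u\geq 0$ on $C_c^\infty(U\cap\Omega)$. By Fatou's lemma, $Q_u\geq0$ then holds on $H^1_0(U\cap\Omega)$.

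Bahri--Lions \cite{BL} showed that the index controls the supremum of a solution for subcritical power growth. The work of Farina \cite{Farina}, Dancer \cite{Dancer} and Dancer--Farina \cite{DF} carried this to supercritical powers below $p_{JL}$ and to the exponential for $n\leq 9$. D\'avila--Dupaigne--Farina \cite{DDF} proved interior regularity of weak finite index solutions of the Lane--Emden equation below $p_{JL}$, and partial regularity above it. For general convex supercritical $f$, Figalli--Zhang \cite{FZ} bounded solutions in terms of their index in convex domains when $3\leq n\leq 9$. These boundedness results all rest on the absence of singular stable solutions. We are not aware of a corresponding result, even for generic domains, in the range where such solutions exist.

\subsection{Main results}
We assume throughout that $f\in C^1([0,\infty))$ is nonnegative, nondecreasing and convex, and that for some $p>1$ and $t_0>0$,
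\[
\tag{$\dagger$} tf'(t)\geq pf(t)>0\qquad\text{for all }t\geq t_0 .
\]
In particular $f(t)\geq ct^p$ for $t\geq t_0$. For a priori bounds we also need
\[
\tag{$\dagger\dagger$} p>\tfrac{n+2}{n-2}.
\]
We set $f(t)=f(0)+f'(0)t$ for $t<0$, so that $f$ is $C^1$, convex and nondecreasing on $\RR$.

\begin{definition}
Let $\cD$ be the set of bounded connected open subsets of $\RR^n$ with smooth boundary, with the $C^\infty$ topology. Normal graphs identify it locally with an open subset of $C^\infty(\partial\Omega)$, so it is a Baire space. A property holds for \emph{generic} $\Omega$ if it holds on a countable intersection of open dense subsets of $\cD$.

For a weak solution $u$, let $\sing u$ be the compact set of points of $\bar\Omega$ in every neighborhood of which $u$ is essentially unbounded. Away from $\sing u$, the solution is $C^{2,\alpha}$ up to the boundary. We call $u$ \emph{classical} if $\sing u=\emptyset$, and \emph{nondegenerate} if in addition $L_u$ has trivial kernel in $H^1_0(\Omega)$.
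\end{definition}

\begin{theorem}\label{theo:reg}
Assume that $n\geq3$ and that $(\dagger)$ holds. For generic $\Omega\in\cD$, every weak solution of \eqref{eq:main} with finite Morse index is classical.
\end{theorem}

\begin{theorem}\label{theo:bound}
Assume that $n\geq 3$ and that $(\dagger)$ and $(\dagger\dagger)$ hold. For each $m\geq0$ there is an open dense set $\cD_m\subset\cD$ with the following property. For $\Omega\in\cD_m$, the positive classical solutions of \eqref{eq:main} with index at most $m$ are nondegenerate and finite in number, and they are bounded locally uniformly in $\Omega$.
\end{theorem}

Example \eqref{eq:JL} shows that some domains must be excluded in Theorem \ref{theo:reg}. In fact, for $f(t)=e^t$ and $n\geq 11$, every domain close to a ball has a dilate carrying a singular stable solution \cite{DD}. Convexity is essential to our proof, and we make no claim about sign-changing solutions.

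\begin{corollary}\label{coro:LE}
Let $f(t)=t^p$ with $p>\frac{n+2}{n-2}$. For generic $\Omega$ and every $m$, problem \eqref{eq:main} has finitely many weak solutions of index $m$, and they are all classical.
\end{corollary}
\begin{proof}
Intersect the generic set of Theorem \ref{theo:reg} with all the sets $\cD_m$.
\end{proof}

\begin{corollary}\label{coro:gelfand}
Assume $(\dagger)$ and $(\dagger\dagger)$, for example $f(t)=e^t$. For generic $\Omega$ and every $m$, there is a closed nowhere dense set $\Lambda_m\subset(0,\infty)$ such that the following hold for positive classical solutions of $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$, with index at most $m$.
\begin{enumerate}
\item For $\lambda\notin\Lambda_m$ they are finite in number and bounded locally uniformly in $\lambda$.
\item Along any continuous path of them with $\|u\|_{L^\infty}\to\infty$, the parameter $\lambda$ converges in $[0,\infty]$.
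\end{enumerate}
\end{corollary}
\begin{proof}
The function $u(\cdot/\sqrt\lambda)$ solves \eqref{eq:main} in $\sqrt\lambda\,\Omega$. Let $\Lambda_m=\{\lambda:\sqrt\lambda\,\Omega\notin\cD_m\}$. This set is closed, and for generic $\Omega$ it contains no rational number. This gives (1). In (2), the limit points of $\lambda$ form an interval whose intersection with $(0,\infty)$ lies in $\Lambda_m$.
\end{proof}

\subsection{Relationship with other generic regularity results}
Theorem \ref{theo:reg} is a semilinear counterpart of the generic regularity of minimal hypersurfaces, proved in dimension eight by Hardt--Simon \cite{HS} and Smale \cite{Smale} for minimizers and by Li--Wang \cite{LW} for locally stable hypersurfaces. We follow Li--Wang in splitting the singular objects into countably many families and counting dimensions in each. Their decomposition comes from a description of isolated singularities. Ours uses only the separability of a space of compact operators, so the singular set can be arbitrary.

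The main new ingredient is the multiplier of Proposition \ref{prop:multiplier}. Its construction uses the concave truncation of Brezis--Cazenave--Martel--Ramiandrisoa \cite{BCMR}, in the form given by Martel \cite{Martel}. The transversality computation for domain variations is the classical one \cite{ST,Henry}. In Section \ref{sec:bound} we apply the Pohozaev identity to a difference of two functions, as in the uniqueness theory for supercritical problems \cite{Schaaf}.

\subsection{Organization}
Section \ref{sec:constraint} constructs the multiplier. Theorem \ref{theo:reg} is proved in Section \ref{sec:reg} and Theorem \ref{theo:bound} in Section \ref{sec:bound}. Appendices \ref{app:stable} and \ref{app:limits} contain the estimates and compactness properties of stable solutions that we use; they do not depend on the other sections.

\section{A linear constraint at singular solutions}\label{sec:constraint}

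For a weak solution $u$, let $\cH(u)$ be the space of functions on $\Omega\setminus\sing u$ that are of class $H^2$ near each point of $\bar\Omega\setminus\sing u$ and have zero trace on $\partial\Omega\setminus\sing u$.

In Lemma \ref{lemm:green} and Proposition \ref{prop:multiplier} we fix a weak solution $u$, a nonempty open set $E\subset\Omega$ with $\bar E\cap\sing u=\emptyset$, and $\tau>0$, and we assume that
\begin{equation}\label{eq:damped}
\tilde Q(\phi):=Q_u(\phi)+\tau\int_E\phi^2\ \geq\ \int_E\phi^2\qquad\text{for all }\phi\in H^1_0(\Omega).
\end{equation}
Write $\chi$ for the indicator function of $E$, and set $V=f'(u)\geq0$ and $\tilde L=L_u+\tau\chi$. Functions on $E$ are extended by zero. By \eqref{eq:damped}, multiplication by $V$ is bounded from $H^1_0(\Omega)$ to $H^{-1}(\Omega)$.

Fix $q>n$. By the Hopf lemma and the $C^1$ estimate for the Dirichlet problem, there are constants $A,A'$ such that, whenever $\|g\|_{L^q(\Omega)}\leq1$, the solution $\psi\in H^1_0(\Omega)$ of $-\Delta\psi=A\chi-g$ satisfies
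\begin{equation}\label{eq:psi}
\psi\geq0,\qquad (-\Delta+\tau\chi)\psi\leq A'\chi-g .
\end{equation}
Taking $g$ to be a positive constant and testing against $\psi$, we find that
\begin{equation}\label{eq:L1}
\int_\Omega y\leq C\int_E y\qquad\text{if }0\leq y\in H^1_0(\Omega)\text{ and }(-\Delta+\tau\chi)y\geq0 .
\end{equation}

The operator $\tilde L$ need not have a spectral gap, but it can be inverted on sources supported in $E$.

\begin{lemma}\label{lemm:green}
If $z\in H^1_0(\Omega)$ and $\tilde Lz\geq0$, then $z\geq0$. Moreover, there is a compact self-adjoint operator $G$ on $L^2(E)$, of norm at most one, such that for every $F\in L^2(E)$:
\begin{enumerate}
\item $GF$ is the restriction to $E$ of some $y\in\cH(u)$ with $\tilde Ly=F$ in $\Omega\setminus\sing u$;
\item if $z\in H^1_0(\Omega)$ and $\tilde Lz\geq F$ in $\Omega$, then $z\geq GF$ in $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
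Testing $\tilde Lz\geq0$ against $z_-=\max\{-z,0\}$ gives $\tilde Q(z_-)\leq0$. By \eqref{eq:damped}, $z_-$ vanishes on $E$ and minimizes $\tilde Q$. Hence $\tilde Lz_-=0$, and \eqref{eq:L1} gives $z_-=0$.

Let $V_j=\min\{V,j\}$ and $\tilde L_j=-\Delta-V_j+\tau\chi$. The quadratic form of $\tilde L_j$ also satisfies \eqref{eq:damped}. Its first Dirichlet eigenfunction is positive on $E$, so its first eigenvalue is positive. Thus $\tilde L_j$ is invertible and obeys the maximum principle. Set $y_j=\tilde L_j^{-1}F$. Then $\int_Ey_j^2\leq\int_EFy_j$, so $\|y_j\|_{L^2(E)}\leq\|F\|_{L^2(E)}$.

If $F\geq0$, then $0\leq y_j\leq y_{j+1}$, and $\|y_j\|_{L^1(\Omega)}\leq C\|F\|_{L^2(E)}$ by \eqref{eq:L1}. By linearity, for every $F$ the $y_j$ obey such a bound and converge in $L^1(\Omega)$ to some $y$. Near a compact subset of $\bar\Omega\setminus\sing u$ the potentials are uniformly bounded, so local elliptic estimates bound $y_j$ in $H^2$ there by $C\|F\|_{L^2(E)}$. Define $GF=y|_E$. Then (1) holds, $G$ is self-adjoint with norm at most one, and $G$ is compact by Rellich's theorem.

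For (2), let $e_j=\tilde L_j^{-1}((V-V_j)z)\in H^1_0(\Omega)$. The maximum principle gives $z\geq y_j+e_j$. Moreover,
\[
\tilde Q(e_j)+\int_\Omega(V-V_j)e_j^2=\int_\Omega(V-V_j)ze_j .
\]
Hence $\int_Ee_j^2\leq\frac14\int_\Omega(V-V_j)z^2$, which tends to zero because $Vz^2\in L^1(\Omega)$.
\end{proof}

The next result is the only place where we exploit the presence of a singularity.

\begin{proposition}\label{prop:multiplier}
Suppose that $u$ is unbounded. Then there is $k\in\cH(u)$, not identically zero on $E$, with $\tilde Lk=0$ in $\Omega\setminus\sing u$ and with the following property. If $F\in L^\infty(E)$ and some $w\in H^1_0(\Omega)$ with $f(w)\in L^1_{\rm loc}(\Omega)$ satisfies
\begin{equation}\label{eq:super}
-\Delta w+\tau\chi(w-u)\geq f(w)+F\qquad\text{in }\Omega,
\end{equation}
then $\int_E kF\leq0$.
\end{proposition}

The idea is as follows. The term $\tau\chi(w-u)$ turns $u$ into a stable solution of a modified equation. As in the Gelfand problem, a singular stable solution is extremal: no positive source can be added to its equation. The admissible sources form a convex set, and $k$ defines a supporting hyperplane. For an isolated singularity, one should think of $k$ as a Green's function of $\tilde L$ with its pole at the singular point.

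\begin{proof}[Proof of Proposition \ref{prop:multiplier}]
Let $\cC$ be the set of all $F\in L^q(\Omega)$ for which \eqref{eq:super} has a solution $w$ as in the statement. Taking $w=u$ shows that $0\in\cC$, and $\cC$ is convex because $f$ is. Take $w=u-\psi$ with $\psi$ as in \eqref{eq:psi}. Since $f$ is nondecreasing, we get
\begin{equation}\label{eq:ball}
g-A'\chi\in\cC\qquad\text{whenever }\|g\|_{L^q(\Omega)}\leq1 .
\end{equation}
In particular $\cC$ has nonempty interior.

We claim that $\cC$ contains no constant $\eps>0$. Suppose that $w$ solves \eqref{eq:super} with $F=\eps$. Fix $T\geq\max\{t_0,\sup_Eu\}$. Let $\theta:\RR\to[0,\eps]$ be smooth, nondecreasing, zero on $(-\infty,T]$, and not identically zero. Set $\Phi(t)=t$ for $t\leq T$, and define $\Phi(t)$ for $t>T$ by
\[
\int_T^{\Phi(t)}\frac{ds}{f(s)}=\int_T^t\frac{ds}{f(s)+\theta(s)} .
\]
By $(\dagger)$ we have $\int_T^\infty (f+\theta)^{-1}<\int_T^\infty f^{-1}<\infty$, so $\Phi$ is bounded above. Also $\Phi\in C^2(\RR)$, $\Phi(t)\leq t$, and for $t\geq T$,
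\[
\Phi'=\frac{f(\Phi)}{f+\theta}\in(0,1],\qquad
\Phi''=\Phi'\,\frac{f'(\Phi)-f'-\theta'}{f+\theta}\leq0 .
\]
Let $\bar w=\Phi(w)\in H^1_0(\Omega)$. Test \eqref{eq:super} against $\Phi'(\min\{w,l\})\phi$ with $0\leq\phi\in C_c^\infty(\Omega)$, use the concavity of $\Phi$, and let $l\to\infty$. This gives
\[
-\Delta\bar w\geq\Phi'(w)\big(f(w)+\eps-\tau\chi(w-u)\big).
\]
By construction $\Phi'(w)(f(w)+\eps)\geq f(\bar w)$. On $E$ we have $\Phi(u)=u$, so concavity gives $\Phi'(w)(w-u)\leq\bar w-u$ there. Therefore $-\Delta\bar w+\tau\chi(\bar w-u)\geq f(\bar w)$, and
\[
\tilde L(\bar w-u)\geq f(\bar w)-f(u)-f'(u)(\bar w-u)\geq0 .
\]
Lemma \ref{lemm:green} yields $u\leq\bar w\leq\sup\Phi$. This contradicts the unboundedness of $u$ and proves the claim.

Thus $0$ is not an interior point of $\cC$. By the Hahn--Banach theorem there is a nonzero $k\in L^{q'}(\Omega)$, $q'=q/(q-1)$, with $\int_\Omega kF\leq0$ for all $F\in\cC$. By \eqref{eq:ball}, $\|k\|_{L^{q'}}\leq A'\int_Ek$, so $k$ does not vanish identically on $E$.

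Finally, let $\phi\in W^{2,q}(\Omega)\cap H^1_0(\Omega)$ vanish near $\sing u$. Then $w=u+t\phi$ satisfies \eqref{eq:super} with equality for a source $F=t\tilde L\phi+o(t)$ in $L^q(\Omega)$. Using both signs of $t$, we obtain $\int_\Omega k\,\tilde L\phi=0$. So, away from $\sing u$, $k$ is a very weak solution of $\tilde Lk=0$ with zero Dirichlet data. The potential is locally bounded there, and $L^p$ regularity gives $k\in\cH(u)$.
\end{proof}

We will combine this with the following consequence of unique continuation.

\begin{lemma}\label{lemm:transverse}
Let $u\not\equiv0$ be a weak solution with $\Omega\setminus\sing u$ connected. Let $P$ be an open ball that meets $\partial\Omega$, with $\bar P\cap\sing u=\emptyset$. Let $Y_i\in C_c^\infty(P;\RR^n)$ have uniformly dense span in $C_c(P;\RR^n)$. If $y\in\cH(u)$ satisfies
\[
L_uy=0\ \text{ in }\Omega\setminus\sing u,\qquad \int_\Omega y\,L_u(Y_i\cdot\nabla u)=0\ \text{ for all }i,
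\]
then $y=0$.
\end{lemma}

\begin{proof}
Since $f\in C^1$, $u$ is of class $H^3$ near $\bar P\cap\bar\Omega$. Green's formula gives
\[
0=\int_\Omega y\,L_u(Y_i\cdot\nabla u)=\int_{\partial\Omega}(Y_i\cdot\nu)\,\partial_\nu u\,\partial_\nu y ,
\]
where $\nu$ is the outer normal. By the Hopf lemma $\partial_\nu u<0$ on $P\cap\partial\Omega$, so $\partial_\nu y=0$ there. The extension of $y$ by zero is then in $H^2_{\rm loc}$ on the connected open set $(\Omega\setminus\sing u)\cup P$. It satisfies $|\Delta y|\leq C|y|$ locally and vanishes on $P\setminus\bar\Omega$. By unique continuation \cite{Aronszajn} it vanishes identically.
\end{proof}

\section{Proof of Theorem \ref{theo:reg}}\label{sec:reg}

Call an open ball rational if its center and radius are. Fix an integer $M\geq1$, a rational ball $P$, and finite unions $U',U$ of rational balls with
\[
\bar U'\subset U,\qquad \bar U\cap\bar P=\emptyset .
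\]
Let $\cD_P\subset\cD$ be the open set of domains whose boundary meets $P$. Let $\cS$ be the set of pairs $(\Omega,u)$ such that $\Omega\in\cD_P$ and $u$ is an unbounded weak solution in $\Omega$ that is stable in $U$ and satisfies $u\leq M$ outside $U'$. Let $\cB\subset\cD_P$ be the set of domains that occur in $\cS$.

Every unbounded weak solution of finite index belongs to one of these countably many families. Indeed, by Corollary \ref{coro:small} we can choose $P$ meeting $\partial\Omega$ with $\bar P\cap\sing u=\emptyset$, and by Lemma \ref{lemm:index} the solution is stable in a neighborhood of $\sing u$.

For $(\Omega,u)\in\cS$, Lemma \ref{lemm:energy} applied to a cover of $\bar U'$ gives
\begin{equation}\label{eq:S-energy}
\int_\Omega|\nabla u|^2=\int_\Omega uf(u)\leq C+Mf(M)|\Omega| .
\end{equation}
It follows that $\cB$ is closed in $\cD_P$. To see this, let $(\Omega_j,u_j)\in\cS$ with $\Omega_j\to\Omega\in\cD_P$. By Lemma \ref{lemm:limits}, a subsequence converges to a weak solution $u$ that is stable in $U$ and at most $M$ outside $U'$. If $u$ were bounded, the same lemma would make $u_j$ bounded on $\bar U'$ for large $j$. So $(\Omega,u)\in\cS$.

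\begin{proposition}\label{prop:empty}
The set $\cB$ has empty interior.
\end{proposition}

Given this, each of the countably many sets $\cB$ is nowhere dense, and Theorem \ref{theo:reg} follows.

\begin{proof}[Proof of Proposition \ref{prop:empty}]
Suppose that $\Omega$ is an interior point of $\cB$. Choose $X_i\in C_c^\infty(P;\RR^n)$, $i\geq1$, with uniformly dense span in $C_c(P;\RR^n)$. After multiplying them by small constants, we have $\sum_i\|X_i\|_{C^l}<\infty$ for every $l$ and $\sum_i\|DX_i\|_{L^\infty}\leq\frac12$, and for each $s$ in the open unit ball $\mathbf B\subset\ell^2$ the diffeomorphism
\[
\Psi_s=\id+\sum_is_iX_i
\]
takes $\Omega$ to a domain $\Omega_s\in\cB$. Note that $\Psi_s$ is the identity outside $P$. For each $s\in\mathbf B$ choose $(\Omega_s,\hat u_s)\in\cS$, and set $u_s=\hat u_s\circ\Psi_s\in H^1_0(\Omega)$. We assume nothing about how this choice depends on $s$.

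Define $\Delta_s$ by $\Delta_s(v\circ\Psi_s)=(\Delta v)\circ\Psi_s$. Then $-\Delta_su_s=f(u_s)$, and $\Delta_s=\Delta$ outside $P$. The coefficients of $\Delta_s$ depend smoothly on $s$ in the uniform norm, with bounded first and second derivatives.

\medskip
\noindent\emph{Step 1: two-sided inequalities.}
Fix a compact neighborhood $K\subset U$ of $\bar U'$, and $\eta\in C_c^\infty(U;[0,1])$ equal to one near $K$. For $\phi\in H^1_0(\Omega_s)$, stability in $U$ gives
\[
\int f'(\hat u_s)\eta^2\phi^2\leq\int|\nabla(\eta\phi)|^2=\int\eta^2|\nabla\phi|^2-\eta(\Delta\eta)\phi^2 .
\]
Moreover $f'(\hat u_s)(1-\eta^2)$ vanishes on $K$ and is at most $f'(M)$ elsewhere. So \eqref{eq:damped} holds for $\hat u_s$ and the set $\Omega_s\setminus K$, with $\tau=1+f'(M)+\|\Delta\eta\|_{L^\infty}$.

Let $E=\Omega\setminus K$. Then $P\cap\Omega\subset E$ and $\Psi_s(E)=\Omega_s\setminus K$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(E)$. Let $G_s$ be the compact operator on $L^2(E)$ obtained by pulling back the operator of Lemma \ref{lemm:green} for $\hat u_s$. Let $\hat k_s$ be given by Proposition \ref{prop:multiplier}, and set $k_s=(\hat k_s\circ\Psi_s)\det D\Psi_s\in L^2(E)$.

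Given $s,s'\in\mathbf B$, put $z=u_{s'}-u_s$ and define two functions in $L^\infty(E)$ by
\[
F=\tau z+(\Delta_{s'}-\Delta_s)u_{s'},\qquad F'=\tau z+(\Delta_{s'}-\Delta_s)u_s .
\]
Then $-\Delta_su_{s'}+\tau\chi z=f(u_{s'})+F$ in $\Omega$. By convexity,
\[
(-\Delta_s-f'(u_s)+\tau\chi)z\geq F .
\]
Lemma \ref{lemm:green} and Proposition \ref{prop:multiplier}, applied in $\Omega_s$, give $z\geq G_sF$ and $\langle k_s,F\rangle\leq0$. Exchanging $s$ and $s'$ replaces $(z,F)$ by $(-z,-F')$. Hence
\begin{equation}\label{eq:two-sided}
G_sF\leq z\leq G_{s'}F'\ \text{ in }E,\qquad \langle k_s,F\rangle\leq0\leq\langle k_{s'},F'\rangle .
\end{equation}

\medskip
\noindent\emph{Step 2: linearization.}
For $a\in\mathbf B$ and $\sigma\in\ell^2$, let
\[
B_a\sigma=\tfrac{d}{dt}\big|_{t=0}\Delta_{a+t\sigma}u_a\in L^2(E).
\]
Define a bounded linear map $\cA_a:\ell^2\times L^2(E)\to L^2(E)\times\RR$ by
\[
\cA_a(\sigma,z)=\big(z-G_a(\tau z+B_a\sigma),\ \langle k_a,\tau z+B_a\sigma\rangle\big).
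\]
To each $s\in\mathbf B$ we attach the point
\[
d_s=(s,\ u_s|_{P\cap\Omega},\ G_s,\ k_s)\in\ell^2\times H^2(P\cap\Omega)\times\cK\times L^2(E),
\]
where $\cK$ is the space of compact operators on $L^2(E)$ with the operator norm. This product is a separable Banach space.

We claim that for each $a$ there is $C_a$ with the following property. If $d_s$ and $d_{s'}$ lie within distance $\delta\leq1$ of $d_a$, and $\sigma=s'-s$ and $z=(u_{s'}-u_s)|_E$, then
\begin{equation}\label{eq:cone}
\|\cA_a(\sigma,z)\|\leq C_a\delta\,(|\sigma|+\|z\|).
\end{equation}
Indeed, let $F_0=\tau z+B_a\sigma$. Taylor's theorem gives $\|F-F_0\|+\|F'-F_0\|\leq C\delta|\sigma|$. So $G_sF$ and $G_{s'}F'$ both lie within $C\delta(|\sigma|+\|z\|)$ of $G_aF_0$ in $L^2(E)$. Likewise, $\langle k_s,F\rangle$ and $\langle k_{s'},F'\rangle$ both lie within $C\delta(|\sigma|+\|z\|)$ of $\langle k_a,F_0\rangle$. Now \eqref{eq:two-sided} gives \eqref{eq:cone}.

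\medskip
\noindent\emph{Step 3: the map $\cA_a$ is onto.}
Since $G_a$ is compact, the map $z\mapsto\cA_a(0,z)$ is Fredholm of index $-1$. So the range of $\cA_a$ is closed, and it suffices to show that its annihilator is trivial.

For this we transport everything to $\Omega_a$ and drop the subscript $a$ and the hats. In these coordinates $G$ is self-adjoint. For the basis vector $e_i\in\ell^2$ and $Y_i=X_i\circ\Psi_a^{-1}$, we have
\begin{equation}\label{eq:B}
Be_i=Y_i\cdot\nabla\Delta u-\Delta(Y_i\cdot\nabla u)=L_u(Y_i\cdot\nabla u).
\end{equation}
Suppose that $(h,c)\in L^2(E)\times\RR$ annihilates the range. By Lemma \ref{lemm:green} and Proposition \ref{prop:multiplier}, the function $Gh-ck$ extends to some $y\in\cH(u)$ with $\tilde Ly=h$. The annihilation condition reads
\[
\langle h,z\rangle=\langle y,\tau z+B\sigma\rangle\qquad\text{for all }\sigma,z .
\]
Taking $\sigma=0$ gives $h=\tau\chi y$, so $L_uy=0$. Taking $z=0$ gives $\int y\,L_u(Y_i\cdot\nabla u)=0$ for all $i$. Corollary \ref{coro:small} allows us to apply Lemma \ref{lemm:transverse}, so $y=0$. Thus $h=0$. Then $ck=0$ on $E$, so $c=0$.

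\medskip
\noindent\emph{Step 4: counting dimensions.}
Regard $\RR^N$ as the span of $e_1,\dots,e_N$. The cokernel of $\cA_a(0,\cdot)$ is finite dimensional, so by Step 3 there is $N=N(a)$ such that the restriction of $\cA_a$ to $\RR^N\times L^2(E)$ is onto. This restriction has index $N-1$, so its kernel has dimension $N-1$. Let $\Pi_a$ be the orthogonal projection onto that kernel. There is $C_a'$ such that
\begin{equation}\label{eq:fredholm}
|\sigma|+\|z\|\leq C_a'\big(\|\cA_a(\sigma,z)\|+\|\Pi_a(\sigma,z)\|\big)\qquad\text{on }\RR^N\times L^2(E).
\end{equation}
Choose $\delta_a\in(0,1]$ with $C_aC_a'\delta_a\leq\frac12$. Let $D_a$ be the set of $s\in\mathbf B$ with $d_s$ at distance less than $\delta_a$ from $d_a$.

By separability, countably many of the sets $D_a$ cover $\mathbf B$. By Baire's theorem, there is an $a$ such that $\bar D_a$ has an interior point $s_0$. Let $\Gamma$ be the closure of $\{(s,u_s|_E):s\in D_a\}$ in $\ell^2\times L^2(E)$. By \eqref{eq:S-energy}, the functions $u_s|_E$ lie in a compact subset of $L^2(E)$, so $\Gamma$ projects onto $\bar D_a$. By continuity, \eqref{eq:cone} holds with $\delta=\delta_a$ whenever $(\sigma,z)$ is the difference of two points of $\Gamma$.

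Consider the slice
\[
\Gamma_0=\{(s,v)\in\RR^N\times L^2(E):(s_0+s,v)\in\Gamma\}.
\]
By \eqref{eq:cone} and \eqref{eq:fredholm}, the difference $(\sigma,z)$ of two points of $\Gamma_0$ satisfies
\[
|\sigma|+\|z\|\leq2C_a'\|\Pi_a(\sigma,z)\| .
\]
So $\Gamma_0$ is a Lipschitz image of a subset of $\RR^{N-1}$, and its projection to $\RR^N$ has measure zero. But this projection contains a neighborhood of the origin, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{theo:bound}}\label{sec:bound}

In this section we assume $(\dagger\dagger)$, so that
\[
\beta:=\frac{n-2}{2}-\frac{n}{p+1}>0 .
\]
Under this hypothesis, solutions of bounded index can blow up only by converging to a singular solution.

\begin{proposition}\label{prop:blowup}
Let $\Omega_j\to\Omega$ in $\cD$, and let $u_j$ be classical solutions in $\Omega_j$ with $\ind u_j\leq m$ and $\sup u_j\to\infty$. Then $\Omega$ carries an unbounded weak solution of index at most $m$.
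\end{proposition}

We first deduce Theorem \ref{theo:bound}. Consider the domains having a neighborhood in $\cD$ on which all classical solutions of index at most $m$ are uniformly bounded. They form an open set, which is dense by Theorem \ref{theo:reg} and Proposition \ref{prop:blowup}. Remove the domains whose first Dirichlet eigenvalue equals $f'(0)$. These form a closed set with empty interior, as one sees by dilation. Call the remaining open dense set $\cO_m$.

Let $\Omega_j\to\Omega\in\cO_m$, and let $u_j$ be positive classical solutions in $\Omega_j$ of index at most $m$. After pulling back to $\Omega$, a subsequence converges in $C^2$ to a solution of index at most $m$. The limit is positive. Otherwise $f(0)=0$, and $u_j/\sup u_j$ subconverges to a nonnegative eigenfunction with eigenvalue $f'(0)$, which we have excluded.

Let $\cD_m$ be the set of $\Omega\in\cO_m$ in which all positive classical solutions of index at most $m$ are nondegenerate. The compactness just shown implies that $\cD_m$ is open. Together with the inverse function theorem, it also implies that these solutions are finite in number.

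Density follows from the usual argument \cite{ST,Henry}, which we include because $f$ is only $C^1$. Fix $\Omega\in\cO_m$, and let $Z$ be its compact set of positive classical solutions of index at most $m$. Fix a ball $P$ meeting $\partial\Omega$, and define $\Omega_s$ and $\Delta_s$ from small fields $X_i$ with dense span, as in Section \ref{sec:reg}. The map
\[
\mathbf B\times(W^{2,q}\cap H^1_0)(\Omega)\to L^q(\Omega),\qquad(s,v)\mapsto\Delta_sv+f(v),
\]
is $C^1$, and its derivative in $v$ is Fredholm of index zero. By \eqref{eq:B} and Lemma \ref{lemm:transverse}, its full derivative is onto at each point of $\{0\}\times Z$. Since $Z$ is compact, this remains true when $s$ is restricted to some $\RR^N$. The zero set of the restricted map is then an $N$-dimensional $C^1$ manifold near $\{0\}\times Z$. For small $s$, it contains the pullback of every positive classical solution in $\Omega_s$ of index at most $m$. By Sard's theorem, its projection to $\RR^N$ has arbitrarily small regular values $s$, and for these $\Omega_s\in\cD_m$.

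\begin{proof}[Proof of Proposition \ref{prop:blowup}]
Pass to a subsequence so that, in each rational ball, $u_j$ is either stable for all large $j$ or unstable for all large $j$. Let $W$ be the set of points of $\bar\Omega$ lying in no ball of the first kind. Since $u_j$ cannot be unstable in $m+1$ disjoint balls, $W$ has at most $m$ points.

For $x\in W$, let $x^*=x$ if $x\in\Omega$ and $x^*=x-\nu(x)$ if $x\in\partial\Omega$. Fix a small $r>0$ and $\eta_x\in C_c^\infty(B_{2r}(x);[0,1])$ equal to one on $B_r(x)$. Set
\[
X(y)=\sum_{x\in W}\eta_x(y)(y-x^*),\qquad W_r=\bigcup_{x\in W}B_r(x).
\]
For $r$ small enough, $DX$ is the identity on $W_r$, and $X\cdot\nu\geq0$ on $\partial\Omega_j$ for large $j$. For $w\in H^2(\Omega_j)\cap H^1_0(\Omega_j)$, integration by parts gives
\[
\int_{\Omega_j}\Delta w\,(X\cdot\nabla w)=\int_{\Omega_j}\Big(\tfrac12|\nabla w|^2\Div X-DX(\nabla w,\nabla w)\Big)+\frac12\int_{\partial\Omega_j}|\nabla w|^2X\cdot\nu .
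\]
Therefore
\begin{equation}\label{eq:pohozaev}
\frac{n-2}{2}\int_{\Omega_j}|\nabla w|^2\leq\int_{\Omega_j}\Delta w\,(X\cdot\nabla w)+C\int_{\Omega_j\setminus W_r}|\nabla w|^2 .
\end{equation}

First take $w=u_j$. By $(\dagger)$, the primitive $f_1(t)=\int_0^tf$ satisfies $(p+1)f_1(t)\leq tf(t)+C$ for $t\geq0$. The first term on the right of \eqref{eq:pohozaev} equals $\int f_1(u_j)\Div X$. By Lemma \ref{lemm:energy}, the integrals of $|\nabla u_j|^2$ and $u_jf(u_j)$ over $\Omega_j\setminus W_r$ are bounded. Since $\int u_jf(u_j)=\int|\nabla u_j|^2$, we obtain $\beta\int|\nabla u_j|^2\leq C$. By Lemma \ref{lemm:limits}, a subsequence converges to a weak solution $u$ with $\ind u\leq m$.

Suppose that $u$ is bounded. Let $M\geq\max\{t_0,1+\sup u\}$ be a constant to be chosen. By Lemma \ref{lemm:limits}, $\{u_j>M\}\subset W_{r/2}$ for large $j$. Set
\[
g=(f-f(M))_+,\qquad g_1(t)=\int_0^tg,\qquad \mu_j=\int_{\Omega_j}g(u_j).
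\]
Then $\mu_j\to0$, again by Lemma \ref{lemm:limits}. For $t>M$ we have $tg'=tf'\geq pg$, so $(p+1)g_1(t)\leq tg(t)$ for all $t$.

Write $u_j=v_j+w_j$, where $v_j$ and $w_j$ vanish on $\partial\Omega_j$ and
\[
-\Delta v_j=f(\min\{u_j,M\}),\qquad-\Delta w_j=g(u_j).
\]
By dominated convergence, the $L^q(\Omega_j)$ norm of $f(\min\{u_j,M\})$ tends to $\|f(u)\|_{L^q(\Omega)}$. Hence $\|v_j\|_{C^1}\leq C_1$ for large $j$, with $C_1$ independent of $M$. The function $w_j$ has $L^1$ norm at most $C\mu_j$ and is harmonic outside $\bar W_{r/2}$, so $\int_{\Omega_j\setminus W_r}|\nabla w_j|^2\leq C\mu_j^2$. Furthermore,
\begin{align*}
\int|\nabla w_j|^2&=\int g(u_j)(u_j-v_j)\geq\int u_jg(u_j)-C_1\mu_j,\\
\int\Delta w_j\,(X\cdot\nabla w_j)&=n\int g_1(u_j)+\int g(u_j)\,X\cdot\nabla v_j\\
&\leq\frac{n}{p+1}\int u_jg(u_j)+C_1\|X\|_{L^\infty}\mu_j .
\end{align*}
Inserting these in \eqref{eq:pohozaev} with $w=w_j$, we find
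\[
\beta M\mu_j\leq\beta\int u_jg(u_j)\leq C_2\mu_j+C\mu_j^2,
\]
with $C_2$ independent of $M$. Choose $M$ with $\beta M\geq C_2+1$. Then $\mu_j\leq C\mu_j^2$, so $\mu_j=0$ for large $j$. As $f$ is strictly increasing on $[t_0,\infty)$, this means that $u_j\leq M$. This contradicts $\sup u_j\to\infty$, so $u$ is unbounded.
\end{proof}

\appendix

\section{Estimates for stable solutions}\label{app:stable}

Estimates of the following kind are known; see \cite{CR,Farina,DDF,Wang}, and \cite{FF} for $\eps$-regularity with general convex $f$. We give short proofs under $(\dagger)$ that are valid up to the boundary. Throughout, $u$ is a weak solution, and balls need not lie in $\Omega$. For $l\geq0$, $w=(u-l)_+$ and $\eta\in C_c^1(\RR^n)$, testing the equation against $w\eta^2$ gives
\begin{equation}\label{eq:test}
\int|\nabla(w\eta)|^2=\int f(u)w\eta^2+\int w^2|\nabla\eta|^2 .
\end{equation}

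\begin{lemma}\label{lemm:energy}
If $u$ is stable in $B_r(x)$, then $\int_{B_{r/2}(x)}|\nabla u|^2+uf(u)\leq C(n,f,r)$.
\end{lemma}

\begin{proof}
Let $\eta=\zeta^{(p+1)/(p-1)}$, where $\zeta\in C_c^\infty(B_r(x);[0,1])$ equals one on $B_{r/2}(x)$. Combine \eqref{eq:test} for $l=0$ with stability and the inequality $t^2f'(t)\geq ptf(t)-C$. This gives
\[
(p-1)\int uf(u)\eta^2\leq C+\int u^2|\nabla\eta|^2\leq C+C\int(u^{p+1}\eta^2)^{\frac2{p+1}} .
\]
Since $t^{p+1}\leq C(tf(t)+1)$, Young's inequality bounds every term here. The gradient bound then follows from \eqref{eq:test}.
\end{proof}

\begin{lemma}\label{lemm:eps}
For each $M\geq0$ there is $\eps=\eps(n,f,M)>0$ with the following property. If $u$ is stable in $B_r(x)$ with $r\leq1$, and $r^{-n}\int_{B_r(x)}(u-M)_+^2\leq\eps$, then $u\leq M+1$ in $B_{r/2}(x)$.
\end{lemma}

\begin{proof}
Fix $\kappa\in(1/p,1)$. By $(\dagger)$ there is $C_M$ such that $f(t)\leq\kappa f'(t)(t-l)+C_M$ whenever $l\in[M,M+1]$ and $t\geq l$. For such $l$, and for $\eta$ supported in $B_r(x)$, stability and \eqref{eq:test} give
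\[
(1-\kappa)\int|\nabla(w\eta)|^2\leq C_M\int w\eta^2+\int w^2|\nabla\eta|^2 .
\]
We now run De Giorgi's iteration. Rescale $B_r(x)$ to $B_1$, which replaces $C_M$ by $r^2C_M\leq C_M$. Let
\[
l_j=M+1-2^{-j},\qquad r_j=\tfrac12+2^{-j-1},\qquad a_j=\int_{B_{r_j}}(u-l_j)_+^2 .
\]
Then $|\{u>l_{j+1}\}\cap B_{r_j}|\leq4^{j+1}a_j$ and $\int_{B_{r_j}}(u-l_{j+1})_+\leq2^{j+1}a_j$. The Sobolev and H\"older inequalities give $a_{j+1}\leq C^{j+1}a_j^{1+2/n}$. So $a_j\to0$ if $a_0$ is small.
\end{proof}

\begin{corollary}\label{coro:small}
Suppose that $u$ is stable in a neighborhood of each point of $\sing u$. Then $\sing u$ has zero capacity and zero $(n-1)$-dimensional measure. In particular, $\Omega\setminus\sing u$ is connected and $\partial\Omega\not\subset\sing u$.
\end{corollary}

\begin{proof}
Since $u\in H^1(\RR^n)$, for every $x$ outside a set of zero capacity there is a finite $M$ with $r^{-n}\int_{B_r(x)}|u-M|^2\to0$ as $r\to0$ \cite[Section 4.8]{EG}. By Lemma \ref{lemm:eps}, no such $x$ lies in $\sing u$. Sets of zero capacity have Hausdorff dimension at most $n-2$ \cite[Section 4.7]{EG}.
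\end{proof}

\begin{lemma}\label{lemm:index}
If $\ind u<\infty$, then $u$ is stable in a neighborhood of $\sing u$.
\end{lemma}

\begin{proof}
We show that $u$ is stable in some neighborhood of any compact set $\Sigma$ of zero capacity. There are smooth functions $0\leq\eta_i\leq1$ vanishing near $\Sigma$, with $\eta_i\to1$ almost everywhere and $\int|\nabla\eta_i|^2\to0$. If $\phi\in C_c^\infty(\Omega)$ has $Q_u(\phi)<0$, then $Q_u(\eta_i\phi)<0$ for large $i$, by Fatou's lemma. So instability in every neighborhood of $\Sigma$ would produce infinitely many test functions with disjoint supports and $Q_u<0$. This is impossible when $\ind u<\infty$.

Applying this to single points, we see that Corollary \ref{coro:small} holds for $u$. We can then take $\Sigma=\sing u$.
\end{proof}

\section{Limits of solutions}\label{app:limits}

\begin{lemma}\label{lemm:limits}
Let $\Omega_j\to\Omega$ in $\cD$, and let $u_j$ be weak solutions in $\Omega_j$ with $\int|\nabla u_j|^2$ bounded. Along a subsequence, $u_j$ converges in $L^2(\RR^n)$ and almost everywhere to a weak solution $u$ in $\Omega$, and $f(u_j)1_{\Omega_j}\to f(u)1_\Omega$ in $L^1(\RR^n)$. Moreover:
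\begin{enumerate}
\item if $\ind u_j\leq m$ for all $j$, then $\ind u\leq m$;
\item if $u_j$ is stable in an open set $U$ for large $j$, then so is $u$;
\item if in (2) the limit $u$ is bounded, then on each compact subset of $U$ we have $u_j\leq1+\sup u$ for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Rellich's theorem, a subsequence converges in $L^2$ and almost everywhere to some $u\in H^1(\RR^n)$ that vanishes outside $\Omega$. Thus $u\in H^1_0(\Omega)$. Since $\int u_jf(u_j)=\int|\nabla u_j|^2$ is bounded, the functions $f(u_j)1_{\Omega_j}$ are equi-integrable. So they converge in $L^1$, and $u$ is a weak solution.

Statement (2) follows from Fatou's lemma. For (1), fix an $(m+1)$-dimensional subspace of $C_c^\infty(\Omega)$. For large $j$ it contains a unit vector $\phi_j$ with $Q_{u_j}(\phi_j)\geq0$. Any limit $\phi$ of the $\phi_j$ has $Q_u(\phi)\geq0$, again by Fatou's lemma. Statement (3) follows from Lemma \ref{lemm:eps} with $M=\sup u$.
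\end{proof}

\begin{thebibliography}{BCMR96}

\bibitem[Aro57]{Aronszajn} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).

\bibitem[BL92]{BL} A. Bahri and P.-L. Lions, \emph{Solutions of superlinear elliptic equations and their Morse indices}, Comm. Pure Appl. Math. 45 (1992).

\bibitem[BB78]{BB} H. Brezis and F. Browder, \emph{Sur une propri\'et\'e des espaces de Sobolev}, C. R. Acad. Sci. Paris 287 (1978).

\bibitem[BCMR96]{BCMR} H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, \emph{Blow up for $u_t-\Delta u=g(u)$ revisited}, Adv. Differential Equations 1 (1996).

\bibitem[BV97]{BV} H. Brezis and J. L. V\'azquez, \emph{Blow-up solutions of some nonlinear elliptic problems}, Rev. Mat. Univ. Complut. Madrid 10 (1997).

\bibitem[CFRS20]{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton and J. Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. 224 (2020).

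\bibitem[CR75]{CR} M. G. Crandall and P. H. Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal. 58 (1975).

\bibitem[Dan08]{Dancer} E. N. Dancer, \emph{Finite Morse index solutions of supercritical problems}, J. Reine Angew. Math. 620 (2008).

\bibitem[DF09]{DF} E. N. Dancer and A. Farina, \emph{On the classification of solutions of $-\Delta u=e^u$ on $\RR^N$: stability outside a compact set and applications}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[DD07]{DD} J. D\'avila and L. Dupaigne, \emph{Perturbing singular solutions of the Gelfand problem}, Commun. Contemp. Math. 9 (2007).

\bibitem[DDF11]{DDF} J. D\'avila, L. Dupaigne and A. Farina, \emph{Partial regularity of finite Morse index solutions to the Lane--Emden equation}, J. Funct. Anal. 261 (2011).

\bibitem[EG92]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

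\bibitem[Far07]{Farina} A. Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\RR^N$}, J. Math. Pures Appl. 87 (2007).

\bibitem[FF26]{FF} A. Figalli and F. Franceschini, \emph{Stable semilinear elliptic equations: $\eps$-regularity \`a la Brezis and dimensional bounds for the singular set}, arXiv:2606.21546.

\bibitem[FZ24]{FZ} A. Figalli and Y. R.-Y. Zhang, \emph{Uniform boundedness for finite Morse index solutions to supercritical semilinear elliptic equations}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[HS85]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

\bibitem[Hen05]{Henry} D. Henry, \emph{Perturbation of the boundary in boundary-value problems of partial differential equations}, Cambridge University Press, 2005.

\bibitem[JL73]{JL} D. D. Joseph and T. S. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973).

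\bibitem[LW22]{LW} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, arXiv:2205.01047.

\bibitem[Mar97]{Martel} Y. Martel, \emph{Uniqueness of weak extremal solutions of nonlinear elliptic problems}, Houston J. Math. 23 (1997).

\bibitem[PZZ21]{PZZ} F. Peng, Y. R.-Y. Zhang and Y. Zhou, \emph{Optimal regularity and Liouville property for stable solutions to semilinear elliptic equations in $\RR^n$ with $n\geq10$}, arXiv:2105.02535.

\bibitem[ST79]{ST} J.-C. Saut and R. Temam, \emph{Generic properties of nonlinear boundary value problems}, Comm. Partial Differential Equations 4 (1979).

\bibitem[Sch00]{Schaaf} R. Schaaf, \emph{Uniqueness for semilinear elliptic problems: supercritical growth and domain geometry}, Adv. Differential Equations 5 (2000).

\bibitem[Sma93]{Smale} N. Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993).

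\bibitem[Wan12]{Wang} K. Wang, \emph{Partial regularity of stable solutions to the Emden equation}, Calc. Var. Partial Differential Equations 44 (2012).

\end{thebibliography}

\end{document}
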